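\documentclass{article}

\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\MS}{\mathrm{SS}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\osc}{\mathrm{osc}\,}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{rem}[thm]{\sc Remark}

\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\title{The Weinstein conjecture for energy levels of restricted contact type over arbitrary configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Weinstein conjectured that a compact hypersurface of contact type with vanishing first real cohomology carries a closed characteristic. In the cotangent bundle of a closed manifold $M$ of dimension at least three, this is known under additional assumptions on the position of the hypersurface or on the topology of $M$. We prove it for every $M$. More generally, we find a closed characteristic on every hypersurface of restricted contact type, and on every $\pi_1$-injective hypersurface of contact type. The result comes from an alternative: a hypersurface of restricted contact type carries either a contractible closed characteristic, or a closed characteristic in each non-trivial free homotopy class, with period bounded linearly by the length of the class.
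\end{abstract}

\section*{Introduction}

Consider a Hamiltonian system on the cotangent bundle $T^*M$ of a closed $n$-dimensional manifold, with Liouville form $\lambda=p\,dq$ and symplectic form $\omega=d\lambda$. If the Hamiltonian is convex on the fibers, many orbits are forced by the topology of the spaces of curves in $M$. One would like to know how much of this is independent of convexity. For orbits defined on a prescribed time interval, Abbondandolo and Figalli \cite{af07} showed that growth conditions and completeness of the flow are enough. Here we study orbits of prescribed energy, that is, the characteristics of a compact hypersurface $\Sigma\subset T^*M$.

In the convex case, almost every energy level carries a periodic orbit, and so does every level of contact type, whatever $M$ is. Above the Ma\~n\'e critical value of the universal covering there are orbits in all the non-trivial free homotopy classes, while below it one finds contractible ones (see Contreras \cite{con06}, and \cite{abb13}). Without convexity, the basic problem is the conjecture of Weinstein \cite{wei79}. In its original form, it says that a compact hypersurface of contact type with $H^1(\Sigma;\R)=0$ has a closed characteristic. Viterbo \cite{vit87} proved it in $\R^{2n}$, and the theorem of Taubes \cite{tau07} settles the case $n=2$.

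For cotangent bundles of higher dimension the known results are of two kinds. Those of the first kind restrict the position of $\Sigma$. Hofer and Viterbo \cite{hv88} treated the hypersurfaces which enclose the zero section, and Weber \cite{web06} found closed characteristics on them in all the non-trivial free homotopy classes. For non-aspherical $M$, Barraud, Damian, Humili\`ere and Oancea \cite{bdho} obtained contractible closed characteristics under homological assumptions on the enclosed domain. The results of the second kind restrict $M$. They cover simply connected manifolds (Viterbo \cite{vit97}), oriented rationally inessential manifolds (Frauenfelder and Pajitnov \cite{fp17}), manifolds with non-zero Hurewicz map $\pi_2(M)\to H_2(M)$ (Albers, Frauenfelder and Oancea \cite{afo17}), products with a circle (Geiges and Zehmisch \cite{gz12}), and manifolds with suitable circle actions (Irie \cite{iri14}). None of the latter applies, for instance, to an orientable hyperbolic manifold. The usual route is to bound the Hofer--Zehnder capacity of the disc cotangent bundle, and the existence of such a bound is an open problem already for hyperbolic surfaces \cite{open}.

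We remove both kinds of restrictions. Our main result is that, for any manifold $M$, every compact hypersurface of restricted contact type in $T^*M$ carries a closed characteristic. In particular, the conjecture holds in all cotangent bundles in the form in which Weinstein stated it. The conclusion also holds for every hypersurface of contact type whose fundamental group injects into that of $M$. One consequence involves no contact assumption at all: for $n\geq 2$, the flow on a compact regular energy level in $T^*M$ is never uniquely ergodic.

Behind these facts is an alternative which resembles the one from the convex theory. If a hypersurface of restricted contact type has no contractible closed characteristic, then it has one in every non-trivial free homotopy class. We prove this for the general non-local boundary conditions of \cite{af07}, together with a linear bound on the period. The precise statements are in section \ref{stat}.

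The proof uses the microlocal theory of sheaves. Let $\Pi$ be the manifold of homotopy classes of paths in $M$. We attach to $\Sigma$ a complex of sheaves $\mathscr{P}$ on $\Pi\times\R$, whose stalk at $(g,t)$ plays the role of a homology generated by the characteristic arcs in the class $g$ with action at least $-t$. The restricted contact condition makes the action bounded from below, uniformly in $g$, so $\mathscr{P}$ is locally constant for $t$ large. Since $\Pi$ is connected, this locally constant complex vanishes either everywhere or nowhere. In the first case we find a contractible closed characteristic. In the second case we pair the complex with its own dual, and we find characteristics in all the other classes.

The complex $\mathscr{P}$ is a version on $\Pi$ of the projectors introduced by Tamarkin \cite{tam18} and Chiu \cite{chi17,chi21}, and it is built from the quantization theorem of Guillermou, Kashiwara and Schapira \cite{gks12}. That traces of such projectors detect closed characteristics is also known, see \cite[section 6.4]{ksz} and the references given there. Looking at the locally constant sheaf at $t=+\infty$ is a device from Guillermou's work on exact Lagrangian submanifolds \cite{gui23}. A related rigidity phenomenon, for the wrapped Fukaya categories of Weinstein subdomains of simply connected cotangent bundles, is due to Lazarev and Sylvan \cite{ls23}. What is new here is the alternative described above and its use for finding orbits. The argument gives no bound on the Hofer--Zehnder capacity, and it does not cover all the hypersurfaces of contact type: see Remark \ref{limits}.

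\section{Basic facts about hypersurfaces of contact type}
\label{basic}

All manifolds and maps are smooth. Let $M$ be a connected manifold without boundary, of dimension $n\geq 2$, and let $\pi:T^*M\to M$ be the projection. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$. By a {\em hypersurface} we mean a compact connected submanifold $\Sigma\subset T^*M$ of codimension one and without boundary. It is of {\em contact type} if $\omega|_\Sigma=d\alpha$ for some contact form $\alpha$. Its closed characteristics are then the periodic orbits of the Reeb vector field $R_\alpha$, and we call them {\em contractible} if they are so in $T^*M$. The form $\lambda|_\Sigma-\alpha$ is closed, and we consider three conditions on it:

\begin{description}
\item[(C1)] $\lambda|_\Sigma=\alpha+df$ for some function $f$ on $\Sigma$.
\item[(C2)] $\Sigma$ is of {\em restricted contact type}: $\alpha$ extends to a primitive of $\omega$ on $T^*M$.
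\item[(C3)] $\lambda|_\Sigma-\alpha$ has zero integral on every loop in $\Sigma$ which is contractible in $T^*M$.
\end{description}

Each condition implies the next one. Condition (C1) is automatic if $H^1(\Sigma;\R)=0$, and (C3) is automatic if $\pi_1(\Sigma)\to\pi_1(M)$ is injective. Condition (C2) means that
\begin{equation}
\label{beta}
\lambda|_\Sigma=\alpha+\pi^*\beta|_\Sigma+df
\end{equation}
for some closed one-form $\beta$ on $M$. In this case the symplectomorphism $(q,p)\mapsto(q,p-\beta(q))$, which commutes with $\pi$, maps $(\Sigma,\alpha)$ onto a hypersurface satisfying (C1).

For the rest of this section $M$ is compact and endowed with a Riemannian metric, and (C1) holds. We extend $f$ to $T^*M$, and we write $\osc f=\max_\Sigma f-\min_\Sigma f$.

\begin{lem}
\label{ham}
The hypersurface $\Sigma$ bounds a compact domain $U$, and it has an outer collar $[1,1+\delta]\times\Sigma$, with first coordinate $\rho$, on which $\lambda=\rho\alpha+df$. There is a Hamiltonian $H:T^*M\to\R$ such that:
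\begin{enumerate}
\item $H=0$ on $U$, and $H>0$ elsewhere;
\item $H=h(\rho)$ on the collar, with $h$ convex, so that $X_H=h'(\rho)R_\alpha$ there;
\item $H(q,p)=|p|$ for $|p|$ large.
\end{enumerate}
\end{lem}

\begin{proof}
Since $n\geq2$, the group $H_{2n-1}(T^*M;\Z_2)$ vanishes and $T^*M$ has one end. So $\Sigma$ bounds a compact domain $U$. The vector field $Y$ defined by $\omega(Y,\cdot)=\lambda-df$ satisfies $(\imath_Y\omega^n)|_\Sigma=n\,\alpha\wedge d\alpha^{n-1}$, hence it is transverse to $\Sigma$. It points outwards, because $\int_\Sigma\alpha\wedge d\alpha^{n-1}=\int_U\omega^n>0$. Its flow at time $\log\rho$ defines the collar. We take $\delta<1/2$ and $h(\rho)=e^{-1/(\rho-1)}$, and we extend this function outwards by a partition of unity.
\end{proof}

Let $\mathscr{X}$ be the set consisting of the Reeb arcs $x:[0,T]\to\Sigma$, $T\geq0$, and of the points of $U$, seen as arcs with $T=0$. We topologize it by identifying it with $(U\times\{0\})\cup(\Sigma\times[0,+\infty))$. The action
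\begin{equation}
\label{action}
\A(x):=\int_x\lambda=T+f(x(T))-f(x(0))\geq T-\osc f
\end{equation}
is a continuous function on $\mathscr{X}$, which is proper and bounded from below.

Let $\Pi$ be the set of homotopy classes, with fixed end-points, of paths in $M$. The end-point map $\Pi\to M\times M$ is a covering, and we use it to lift the product metric to $\Pi$. The classes of the constant paths form a compact submanifold $M_0\cong M$. Every path can be shrunk to its initial point, so $\Pi$ is connected. More precisely, the class of a path of length $\ell$ has distance at most $\ell$ from $M_0$. The class of $\pi\circ x$, for $x\in\mathscr{X}$, is denoted by $g(x)\in\Pi$. It depends continuously on $x$.

Following \cite{af07}, we fix a closed submanifold $Q$ of $M\times M$, with conormal bundle $N^*Q$, and we consider the boundary condition
\begin{equation}
\label{bdry}
(x(0),-x(T))\in N^*Q.
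\end{equation}
If $Q$ is the diagonal, (\ref{bdry}) says that $x$ is closed. If $Q$ is a point, it says that $x$ joins two given fibers. The components of the space $C_Q([0,1],M)$ of continuous paths $\gamma$ with $(\gamma(0),\gamma(1))\in Q$ correspond bijectively to the components $Z$ of the inverse image of $Q$ in $\Pi$. Each $Z$ is a submanifold and a closed subset of $\Pi$, in general non-compact. If $\mathscr{C}$ is a component of $C_Q([0,1],M)$, we denote by $\ell(\mathscr{C})$ the infimum of the lengths of its elements.

\section{Statement of the results}
\label{stat}

Our existence theorem makes no assumption on the topology of $M$, nor on the position of $\Sigma$.

\begin{thm}
\label{main}
Let $M$ be a connected manifold of dimension at least two, and let $\Sigma\subset T^*M$ be a hypersurface of contact type satisfying (C3). Then $\Sigma$ carries a closed characteristic. In particular, this holds if $H^1(\Sigma;\R)=0$, if $\Sigma$ is of restricted contact type, or if $\pi_1(\Sigma)\to\pi_1(M)$ is injective.
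\end{thm}

The cases in which $M$ is simply connected or non-compact are known, and we shall quote them. The other ones rest on the following result.

\begin{thm}
\label{alt}
Let $M$ be compact, and let $\Sigma\subset T^*M$ be a hypersurface of contact type which satisfies (C1) and has no contractible closed characteristic. Then there is a number $C$ with the following property. For every closed submanifold $Q$ of $M\times M$ and every component $\mathscr{C}$ of $C_Q([0,1],M)$ containing no constant path, there is a Reeb arc $x:[0,T]\to\Sigma$ which satisfies (\ref{bdry}), whose projection, reparametrized on $[0,1]$, belongs to $\mathscr{C}$, and such that
\[
0<T\leq C\,(1+\ell(\mathscr{C})).
\]
\end{thm}

Let us take $Q$ to be the diagonal. This boundary condition is not affected by the translation which turns (C2) into (C1). Moreover, orbits in different primitive free homotopy classes are geometrically distinct, and in negative curvature the number of such classes grows exponentially with the length \cite{mar69}. Hence:

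\begin{cor}
\label{cor1}
Let $M$ be compact, and let $\Sigma\subset T^*M$ be a hypersurface of restricted contact type. Then at least one of the following statements holds:
\begin{enumerate}
\item $\Sigma$ carries a contractible closed characteristic;
\item every non-trivial free homotopy class $\mathscr{C}$ of loops in $M$ contains the projection of a periodic Reeb orbit of period at most $C(1+\ell(\mathscr{C}))$, where $C$ does not depend on $\mathscr{C}$.
\end{enumerate}
In case (b), if $M$ admits a metric of negative curvature, the number of geometrically distinct closed characteristics of period at most $T$ grows at least exponentially in $T$.
\end{cor}

Neither statement can be dropped. A small sphere in a Darboux chart has only contractible closed characteristics, and the unit cotangent bundle of a metric of non-positive curvature has no contractible one.

Next, let $(W,\lambda_W)$ be a Liouville domain. Up to a constant factor, every contact form defining the contact structure of a component of $\partial W$ is the restriction of $\lambda_W$ to a hypersurface in $W$, obtained by pushing that component inwards along the Liouville flow. Theorem \ref{main} then gives:

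\begin{cor}
\label{cor2}
Assume that the connected $2n$-dimensional Liouville domain $(W,\lambda_W)$, $n\geq 2$, has a symplectic embedding into the cotangent bundle of some $n$-manifold, which is either exact or injective on fundamental groups. Then every Reeb vector field of the contact manifold $\partial W$ has a periodic orbit.
\end{cor}

Our last consequence concerns arbitrary hypersurfaces. The way to derive it from an existence theorem is due to Ginzburg and Niche \cite{gn15}; compare with \cite[Corollary F]{bdho}.

\begin{cor}
\label{cor3}
Let $M$ be compact, of dimension at least two. Then the characteristic flow of a hypersurface $\Sigma\subset T^*M$ is never uniquely ergodic.
\end{cor}

\begin{proof}
As in Lemma \ref{ham}, $\Sigma$ bounds a compact domain $U$. Let $V$ be a nowhere vanishing vector field tangent to the characteristics, with flow $\psi_t$. The volume form $\mu$ defined by $\imath_V\mu=\omega^{n-1}|_\Sigma$ is invariant, and
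\[
\int_\Sigma\lambda(V)\,\mu=\int_\Sigma\lambda\wedge\omega^{n-1}=\int_U\omega^n\neq0.
\]
If the flow is uniquely ergodic, the time averages of $\lambda(V)$ converge uniformly to a non-zero constant. So $\alpha=\frac1T\int_0^T\psi_t^*(\lambda|_\Sigma)\,dt$ does not vanish on $V$ when $T$ is large. The Lie derivative of $\lambda|_\Sigma$ along $V$ is exact, so $\alpha$ is a contact form satisfying (C1). The periodic orbit given by Theorem \ref{main} supports a second invariant probability measure, a contradiction.
\end{proof}

\section{Sheaves and their microsupports}
\label{sheaves}

Let $\kk=\Z_2$. We denote by $D(X)$ the unbounded derived category of sheaves of $\kk$-vector spaces on the manifold $X$, and all functors are derived. If $S\subset X$ is locally closed, $\kk_S$ is the constant sheaf on $S$ extended by zero. The dualizing complex is $\omega_X=\kk_X[\dim X]$. A complex is {\em locally constant} if it is locally isomorphic to a constant complex. In tensor products we omit pull-backs by projections.

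The microsupport $\MS(F)$ of $F\in D(X)$ is a closed conic subset of $T^*X$. A covector lies outside it if it has a neighborhood $\Omega$ such that $(\Gamma_{\{\varphi\geq0\}}F)_y=0$ whenever $\varphi(y)=0$ and $d\varphi(y)\in\Omega$. If zero is a regular value of $\varphi$, the non-zero elements of $\MS(\kk_{\{\varphi\geq0\}})$ are the positive multiples of $d\varphi$ along $\{\varphi=0\}$, and those of $\MS(\kk_{\{\varphi>0\}})$ are the negative ones. We need the following standard properties.

\begin{description}
\item[(S1)] In a distinguished triangle, the microsupport of each term is contained in the union of the other two. Passing to a direct summand, or tensoring by a locally constant complex, does not enlarge the microsupport. A complex is locally constant if and only if its microsupport lies in the zero section.
\item[(S2)] If $\MS(F)\cap(-\MS(F'))$ lies in the zero section, then $\MS(F\otimes F')\subset\MS(F)+\MS(F')$.
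\item[(S3)] Let $j:X'\to X$ be non-characteristic for $F$, meaning that no non-zero element of $\MS(F)$ is pulled back to zero. Then every element of $\MS(j^{-1}F)$ is the pull-back of an element of $\MS(F)$, and $j^!F\cong j^{-1}F[\dim X'-\dim X]$.
\item[(S4)] If $u:X\to X'$ is proper on the support of $F$, then every element of $\MS(u_!F)$ pulls back, at some point of the corresponding fiber of $u$, to an element of $\MS(F)$.
\item[(S5)] Let $u:X\times\R\to X$ be the projection, and let $F\in D(X\times\R)$. If $w\in\MS(u_!F)$, there is a sequence $(w_j;s_j,\sigma_j)\in\MS(F)\subset T^*X\times T^*\R$ such that $w_j\to w$ and $\sigma_j\to0$. The points $s_j\in\R$ need not be bounded.
\item[(S6)] Let $F$ be a complex on an open interval with coordinate $y$. If $\MS(F)$ contains no positive multiple of $dy$, then the restriction $H^*((a,b);F)\to H^*((a,b');F)$ is an isomorphism for all $a<b'<b$ in the interval.
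\item[(S7)] Let $F\in D(X\times\R)$ be locally bounded, and let $\Omega\subset T^*X$ be open. If $\sigma=0$ for every $(w;s,\sigma)\in\MS(F)$ with $w\in\Omega$, then $\MS(F)\cap(\Omega\times T^*\R)$ is invariant under the translations in $s$.
\end{description}

Properties (S1)--(S4) and (S6) are in \cite[Chapter V]{ks90}. Property (S5) is Tamarkin's estimate, see \cite{tam18} and \cite[Theorem 1.16]{gs14}. For the extension of these properties to unbounded complexes see \cite{rs18}; that is also the setting of \cite{tam18,ksz}. Property (S7) is a case of the involutivity theorem \cite[Theorem 6.5.4 and Proposition 6.5.2]{ks90}.

Hamiltonian flows enter through the following result. It is obtained by applying to $F$ the kernel of \cite[Theorem 3.7]{gks12}.

\begin{thm}[Guillermou, Kashiwara, Schapira]
\label{gks}
Let $X$ be a manifold, not necessarily compact. Let $G$ be a smooth function on the complement of the zero section in $T^*X$, positively homogeneous of degree one, whose Hamiltonian flow $\Phi_s$ is complete. For every bounded $F\in D(X)$ there is a locally bounded $\mathscr{K}\in D(X\times\R)$ such that $\mathscr{K}|_{s=0}\cong F$, and such that every non-zero element of $\MS(\mathscr{K})$ has the form $(\Phi_s(w);s,-G(w))$, where $w$ is a non-zero element of $\MS(F)$.
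\end{thm}

\section{The complex associated to a hypersurface}
\label{kernel}

In this section and in the next one $M$ is compact, $\Sigma$ satisfies (C1), and $U$ and $H$ are given by Lemma \ref{ham}. We set $r=\max_U|p|$ and $X=\Pi\times\R$, and we denote by $v:X\to\Pi$ the projection. Elements of $T^*X$ are written as
\[
w=(g,t;\xi_0,\xi_1,\tau),
\]
where $\xi_0$ and $\xi_1$ are covectors of $M$ at the initial and at the final point of $g$. To each $x\in\mathscr{X}$ we associate the covector
\[
w(x):=\bigl(g(x),-\A(x);\,-x(0),\,x(T),\,1\bigr).
\]
Finally, let $\mathscr{I}=\kk_{M_0\times[0,+\infty)}$. Its microsupport is given by
\begin{equation}
\label{ssi}
\MS(\mathscr{I})=\{g\in M_0,\ \xi_0=-\xi_1,\ t\geq0,\ \tau\geq0,\ t\tau=0\}.
\end{equation}

\begin{prop}
\label{proj}
There exists $\mathscr{P}\in D(X)$ such that:
\begin{enumerate}
\item every non-zero element of $\MS(\mathscr{P})$ is a positive multiple of $w(x)$, for some $x\in\mathscr{X}$;
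\item $v_!\mathscr{P}=0$;
\item $\Hom(\mathscr{I},\mathscr{P})\neq0$.
\end{enumerate}
\end{prop}

To construct $\mathscr{P}$, we let $\mathscr{I}$ evolve by the flow of $H$ and then we integrate out the time. For $\xi\in T^*M$ and $\tau\in\R$ we set
\[
\hat H(\xi,\tau)=|\tau|\,H(\xi/|\tau|)\quad\mbox{if }\tau\neq0,\qquad \hat H(\xi,0)=|\xi|.
\]
By Lemma \ref{ham} (c), this non-negative homogeneous function is continuous, and it is smooth where $(\xi,\tau)\neq0$. We regard it as a function of the variables $(\xi_1,\tau)$ on $T^*X$. Since it is not smooth where $(\xi_1,\tau)=0$ and $\xi_0\neq0$, a cut-off is needed. The function $\nu=\hat H^2+\tau^2$ satisfies $|\xi_1|^2\leq\kappa\nu$ for some constant $\kappa$. Let $\chi$ be a compactly supported function which equals $1$ on $[0,\kappa+1]$, and let
\[
G=\chi\bigl(|\xi_0|^2/\nu\bigr)\,\hat H,
\]
extended by zero where $\nu=0$. Then $G$ is homogeneous of degree one and smooth outside the zero section. Its flow is complete, because $G$ descends to the cotangent bundle of the compact manifold $M\times M\times\R/\Z$. We have $G=\hat H$ on the open set $\{|\xi_0|^2<(\kappa+1)\nu\}$. This set contains the non-zero elements of $\MS(\mathscr{I})$, and it is invariant, because the flow of $\hat H$ preserves $\xi_0$, $\tau$ and $\hat H$. Along this flow, if $\tau>0$, the curve $z=\xi_1/\tau$ is an orbit of $X_H$, and $t$ varies with speed $\partial_\tau\hat H=H(z)-\lambda(X_H(z))$.

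Let $\mathscr{K}\in D(X\times\R)$ be given by Theorem \ref{gks} for $F=\mathscr{I}$. By (\ref{ssi}), every $(w;s,\sigma)\in\MS(\mathscr{K})$ satisfies
\begin{equation}
\label{energy}
\tau\geq0,\qquad -\sigma=\hat H(-\xi_0,\tau)=\hat H(\xi_1,\tau).
\end{equation}
In particular, $\sigma=0$ if $w=0$. If moreover $\tau>0$ and $s\geq0$, there is an orbit $z:[0,s]\to T^*M$ of $X_H$ such that
\begin{equation}
\label{orbit}
g=[\pi\circ z],\qquad(\xi_0,\xi_1)=\tau\,(-z(0),z(s)),\qquad t=sH(z)-\int_z\lambda.
\end{equation}
Let $u:X\times\R\to X$ be the projection, and set
\[
\mathscr{J}=u_!(\mathscr{K}\otimes\kk_{\{s\geq0\}}),\qquad\mathscr{P}_0=u_!(\mathscr{K}\otimes\kk_{\{s>0\}})[1].
\]
The exact sequence $0\to\kk_{\{s>0\}}\to\kk_{\{s\geq0\}}\to\kk_{\{s=0\}}\to0$ induces a distinguished triangle
\begin{equation}
\label{triangle}
\mathscr{J}\to\mathscr{I}\to\mathscr{P}_0\to\mathscr{J}[1].
\end{equation}

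\begin{lem}
\label{ssp}
The complex $\mathscr{P}_0$ has property (a) of Proposition \ref{proj}.
\end{lem}

\begin{proof}
Let $w=(g,t;\xi_0,\xi_1,\tau)$ be a non-zero element of $\MS(\mathscr{P}_0)$. By (S2) and (S5), there are $(w_j;s_j,\sigma_j)\in\MS(\mathscr{K})$ and numbers $\mu_j\geq0$ such that $s_j\geq0$, $w_j\to w$, and $\sigma_j-\mu_j\to0$. Since $\sigma_j\leq0$, we have $\sigma_j\to0$. By (\ref{energy}), $\hat H(-\xi_0,\tau)=\hat H(\xi_1,\tau)=0$. If $\tau$ were zero, then $w$ would be zero. So $\tau>0$, and for $j$ large $w_j$ is described by (\ref{orbit}), with orbits $z_j:[0,s_j]\to T^*M$ such that $H(z_j)\to0$.

If infinitely many $z_j$ lie in $U$, these orbits are constant. Then $w$ is a positive multiple of $w(x)$, where $x$ is a point of $U$.

Otherwise, for $j$ large $z_j$ lies on a level $\{\rho_j\}\times\Sigma$ of the collar, with $\rho_j>1$ and $\rho_j\to1$. Its component in $\Sigma$ is a reparametrized Reeb arc $x_j:[0,T_j]\to\Sigma$, where $T_j=s_jh'(\rho_j)$. Since $\lambda=\rho\alpha+df$ on the collar, the coordinate $t_j$ of $w_j$ is
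\[
t_j=-T_j\Bigl(\rho_j-\frac{h(\rho_j)}{h'(\rho_j)}\Bigr)-f(z_j(s_j))+f(z_j(0)).
\]
By convexity $0<h(\rho_j)\leq(\rho_j-1)h'(\rho_j)$, so the factor in brackets lies in $[1,\rho_j]$. Since $t_j\to t$, the sequence $(T_j)$ is bounded. Hence a subsequence of $(x_j)$ converges to some $x\in\mathscr{X}$. Passing to the limit in (\ref{orbit}) and in the formula for $t_j$, we find that $w$ is a positive multiple of $w(x)$.
\end{proof}

\begin{lem}
\label{unit}
The morphism $\mathscr{I}\to\mathscr{P}_0$ in (\ref{triangle}) is not zero.
\end{lem}

\begin{proof}
If it were zero, $\mathscr{I}$ would be a direct summand of $\mathscr{J}$. By (\ref{ssi}), $\MS(\mathscr{I})$ meets the open set
\[
\Omega=\{w\in T^*X\mid\tau>0,\ \xi_1/\tau\in\mathrm{int}\,U\}.
\]
So it is enough to show that $\MS(\mathscr{J})$ does not meet $\Omega$.

We introduce one more real variable $b$, and the set $S=\{(s,b)\mid0\leq s<b\}$. Let $\mathscr{J}'\in D(X\times\R)$ be the direct image of $\mathscr{K}\otimes\kk_S$ by the map which forgets $s$. This map is proper on the support, so $\mathscr{J}'$ is locally bounded. The elements of $\MS(\kk_S)$ have the form $\mu_1\,ds+\mu_2\,(ds-db)$, with $\mu_1,\mu_2\geq0$. By (S2) and (S4), each element of $\MS(\mathscr{J}')$ can be written as $(w;b,-\mu_2)$, where
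\[
\sigma+\mu_1+\mu_2=0\quad\mbox{for some }(w;s,\sigma)\in\MS(\mathscr{K})\mbox{ and some }\mu_1,\mu_2\geq0.
\]
If $w\in\Omega$, then $\sigma=0$ by (\ref{energy}), and therefore $\mu_2=0$. By (S7), the set $\MS(\mathscr{J}')\cap(\Omega\times T^*\R)$ is invariant under the translations in $b$. As $\mathscr{J}'$ vanishes for $b<0$, this set is empty.

The direct image with compact supports of $\kk_S$ by $(s,b)\mapsto s$ is $\kk_{\{s\geq0\}}[-1]$. Hence the direct image with compact supports of $\mathscr{J}'$ on $X$ is $\mathscr{J}[-1]$. Since $\Omega$ is open, (S5) gives $\MS(\mathscr{J})\cap\Omega=\emptyset$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proj}]
By Lemma \ref{ssp}, we have $|\xi_0|\leq r\tau$ and $|\xi_1|\leq r\tau$ on $\MS(\mathscr{P}_0)$. By (S5), the complex $\mathscr{B}=v_!\mathscr{P}_0$ is locally constant, and so is $v^!\mathscr{B}=v^{-1}\mathscr{B}[1]$. We define $\mathscr{P}$ by completing the unit of the adjunction to a distinguished triangle
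\[
\mathscr{P}\to\mathscr{P}_0\to v^!\mathscr{B}\to\mathscr{P}[1].
\]
Property (a) follows from Lemma \ref{ssp} and (S1). The fibers of $v$ are lines, so the counit $v_!v^!\to\mathrm{id}$ is an isomorphism. Thus $v_!$ turns the second arrow into an isomorphism, which proves (b). Finally, $v_!\mathscr{I}=0$, because a closed half-line has no cohomology with compact supports. So $\Hom(\mathscr{I},v^!\mathscr{B})=0$, and the non-zero morphism of Lemma \ref{unit} factors through $\mathscr{P}$. This proves (c).
\end{proof}

\section{Proof of Theorem \ref{alt}}

We only use the three properties listed in Proposition \ref{proj}. By (a) and (\ref{action}),
\begin{equation}
\label{lc}
\mathscr{P}\mbox{ is locally constant on the connected manifold }\Pi\times(\osc f,+\infty).
\end{equation}
By (a), the non-zero elements of $\MS(\mathscr{P})$ have $\tau>0$. So for every map $j$ with values in $\Pi$, the map $j\times\mathrm{id}_\R$ is non-characteristic for $\mathscr{P}$.

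Let $Q$ be a closed submanifold of $M\times M$, and let $Z$ be a component of its inverse image in $\Pi$. We denote by $\mathscr{X}_Z$ the set of all $x\in\mathscr{X}$ which satisfy (\ref{bdry}) and $g(x)\in Z$. Let $\mathscr{P}_Z$ be the restriction of $\mathscr{P}$ to $Z\times\R$, and let $a:Z\times\R\to\R$ be the projection. For a locally constant complex $E$ on $Z$ we set
\[
\mathscr{T}(Z,E):=a_!(\mathscr{P}_Z\otimes E)\in D(\R).
\]
By base change, the projection formula and Proposition \ref{proj} (b),
\begin{equation}
\label{total}
H^*_c\bigl(\R;\mathscr{T}(Z,E)\bigr)=H_c^*\bigl(Z;(v_!\mathscr{P})|_Z\otimes E\bigr)=0.
\end{equation}

\begin{lem}
\label{trace}
If the open interval $I$ contains none of the numbers $-\A(x)$, $x\in\mathscr{X}_Z$, then $\mathscr{T}(Z,E)$ is constant on $I$.
\end{lem}

\begin{proof}
It is enough to prove local constancy, so we may assume that $I$ is bounded and that the hypothesis holds for $\overline{I}$. If $g(x)\in Z$, let $\zeta(x)$ be the restriction of $(-x(0),x(T))$ to $T_{g(x)}Z$. It vanishes exactly when $x$ satisfies (\ref{bdry}). The set of all $x\in\mathscr{X}$ with $g(x)\in Z$ and $-\A(x)\in\overline{I}$ is compact, because $\A$ is proper and $Z$ is closed. So $|\zeta(x)|\geq\epsilon$ on this set, for some $\epsilon>0$. By (S3) and (S1), every covector $(\zeta,\tau)$ in the microsupport of $\mathscr{P}_Z\otimes E$ over $Z\times I$ satisfies
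\[
|\zeta|\geq\epsilon|\tau|.
\]
The Riemannian manifold $Z$ is complete, so there is a smooth proper function $\varphi:Z\to\R$ with $|d\varphi|\leq1$. By (S4), every covector $(\eta,\tau)$ in the microsupport of $(\varphi\times\mathrm{id})_!(\mathscr{P}_Z\otimes E)$ over $\R\times I$ satisfies $|\eta|\geq\epsilon|\tau|$. We now apply (S5) to the projection $\R\times I\to I$. It shows that over $I$ the microsupport of $\mathscr{T}(Z,E)$ lies in the zero section.
\end{proof}

From now on we assume that $\Sigma$ has no contractible closed characteristic.

\begin{lem}
\label{nonzero}
All the stalks of $\mathscr{P}$ on $\Pi\times(\osc f,+\infty)$ are non-zero.
\end{lem}

\begin{proof}
Suppose that one of them is zero. Then they all are, by (\ref{lc}). We take $Q$ to be the diagonal and $Z=M_0$, and we set $\mathscr{T}=\mathscr{T}(M_0,\kk_{M_0})$. Since there are no contractible closed characteristics, $\mathscr{X}_{M_0}$ consists of the arcs with $T=0$, whose action is zero. By Lemma \ref{trace}, $\mathscr{T}$ is constant on $(-\infty,0)$ and on $(0,+\infty)$. It vanishes for $t$ large, so it is supported in $(-\infty,0]$.

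As $M_0$ is compact, (S3) and (S4) show that $-dt$ is not in $\MS(\mathscr{T})$. By the definition of the microsupport, the stalk $\mathscr{T}_0=(\Gamma_{\{t\leq0\}}\mathscr{T})_0$ is zero. Thus $\mathscr{T}$ is the extension by zero of a constant complex on $(-\infty,0)$, and (\ref{total}) forces $\mathscr{T}=0$.

Let $i:M_0\times\R\to X$ be the inclusion. We have $\mathscr{I}=i_*a^{-1}\kk_{[0,+\infty)}$, and $a_*=a_!$ by compactness. By adjunction and (S3),
\[
\Hom(\mathscr{I},\mathscr{P})=\Hom\bigl(\kk_{[0,+\infty)},a_*i^!\mathscr{P}\bigr)=\Hom\bigl(\kk_{[0,+\infty)},\mathscr{T}[-n]\bigr)=0.
\]
This contradicts Proposition \ref{proj} (c).
\end{proof}

The next lemma is responsible for the bound on the period. We fix a point $g_0\in M_0$ and a number $t_+>\osc f$, and we denote by $\mathscr{P}_g$ the restriction of $\mathscr{P}$ to the line $\{g\}\times\R$.

\begin{lem}
\label{death}
There is a number $t_-<0$ such that for every $g\in\Pi$, setting $t_g=t_--2r\,\dist(g_0,g)$, the natural homomorphism
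\begin{equation}
\label{ext}
H^*_c\bigl((t_+,+\infty);\mathscr{P}_g\bigr)\to H^*_c\bigl((t_g,+\infty);\mathscr{P}_g\bigr)
\end{equation}
is not injective.
\end{lem}

\begin{proof}
By (\ref{lc}) and Lemma \ref{nonzero}, there is a non-zero homogeneous class $e_0\in H^*_c((t_+,+\infty);\mathscr{P}_{g_0})$. The direct limit of $H^*_c((t,+\infty);\mathscr{P}_{g_0})$ for $t\to-\infty$ is $H_c^*(\R;\mathscr{P}_{g_0})$, which is zero by Proposition \ref{proj} (b). So we can choose $t_-<0$ in such a way that (\ref{ext}) kills $e_0$ when $g=g_0$.

Given $g$, let $d=\dist(g_0,g)$, and let $y\mapsto g_y$, $y\in\R$, be a unit speed geodesic in $\Pi$ which starts at $g_0$ and satisfies $g_d=g$. Let $\epsilon>0$ be such that $2r\epsilon<t_+-t_-$. Let $F$ be the pull-back of $\mathscr{P}$ to $(-\epsilon,+\infty)\times\R$ by the map $(y,t)\mapsto(g_y,t)$. By (S3), every covector $\eta\,dy+\tau\,dt$ in $\MS(F)$ satisfies
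\begin{equation}
\label{cone}
|\eta|\leq\sqrt2\,r\tau.
\end{equation}
Consider the open sets $O_+=\{t>t_+\}\subset O=\{t>t_--2ry\}$. Let $\mathscr{S}_+$ and $\mathscr{S}$ be the direct images with compact supports of $F\otimes\kk_{O_+}$ and $F\otimes\kk_O$ on the interval $(-\epsilon,+\infty)$. The inclusion induces a morphism $\mathscr{S}_+\to\mathscr{S}$, which on the cohomology of the stalks at $0$ and at $d$ is (\ref{ext}) for $g_0$ and for $g$, respectively.

By (\ref{cone}), no positive multiple of $2r\,dy+dt$ is in $\MS(F)$, so (S2) applies to $F\otimes\kk_O$. The covectors in its microsupport have components $(\eta-2r\mu,\tau-\mu)$, where $\mu\geq0$ and $(\eta,\tau)$ satisfies (\ref{cone}). Since $\eta-2r\mu\leq2r(\tau-\mu)$, property (S5) shows that $\MS(\mathscr{S})$ contains no positive multiple of $dy$.

By (\ref{lc}), $\mathscr{S}_+$ is constant. So $e_0$ extends to a class $e\in H^*((-\epsilon,+\infty);\mathscr{S}_+)$, all of whose germs are non-zero. The image of $e$ in the cohomology of $\mathscr{S}$ has zero germ at $0$, so it vanishes on some interval $(-\epsilon',\epsilon')$. By (S6), it vanishes on $(-\epsilon',d+1)$. Hence the germ of $e$ at $d$ is a non-zero element of the kernel of (\ref{ext}).
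\end{proof}

We can now conclude. Let $\mathscr{C}$ be a component of $C_Q([0,1],M)$ containing no constant path, and let $Z\subset\Pi$ be the corresponding component. We choose $g\in Z$ represented by a path of length at most $\ell(\mathscr{C})+1$, so that
\begin{equation}
\label{dist}
\dist(g_0,g)\leq\sqrt2\,\mathrm{diam}\,M+\ell(\mathscr{C})+1.
\end{equation}
By (\ref{lc}), on $Z\times(\osc f,+\infty)$ the complex $\mathscr{P}_Z$ is the pull-back of a locally constant complex $A$ on $Z$. We take as coefficients its Verdier dual, which is again locally constant:
\[
E=\mathscr{H}om(A,\omega_Z),\qquad\mathscr{T}=\mathscr{T}(Z,E).
\]
The stalk of $E$ at $g$ is $A_g^*[\dim Z]$, where $A_g^*$ is the dual of the stalk $A_g$. The inclusion $i:\{g\}\times\R\to Z\times\R$ is non-characteristic for $\mathscr{P}_Z\otimes E$, so $i^!(\mathscr{P}_Z\otimes E)\cong\mathscr{P}_g\otimes A_g^*$ by (S3). Applying $a_!$ to the counit $i_*i^!\to\mathrm{id}$, we obtain a morphism
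\[
\phi:\mathscr{P}_g\otimes A_g^*\to\mathscr{T}
\]
in $D(\R)$. Over $(\osc f,+\infty)$ both complexes are constant, and $\phi$ is the first arrow in
\[
A_g\otimes A_g^*=\Gamma_{\{g\}}(Z;A\otimes E)\to\Gamma_c(Z;A\otimes E)\to\Gamma_c(Z;\omega_Z)\to\kk,
\]
the other two being evaluation and integration. The composition of the three arrows is the duality pairing, because integration restricts to the canonical isomorphism $\Gamma_{\{g\}}(Z;\omega_Z)\cong\kk$.

By Lemma \ref{death}, the kernel of (\ref{ext}) contains a non-zero homogeneous class
\[
e\in H^*_c\bigl((t_+,+\infty);\mathscr{P}_g\bigr)\cong H^{*-1}(A_g).
\]
Let $e^*$ be a cohomology class of $A_g^*$ whose pairing with $e$ is not zero. By what we have just seen, $\phi(e\otimes e^*)$ is a non-zero element of $H^*_c((t_+,+\infty);\mathscr{T})$. By naturality, its image in $H^*_c((t_g,+\infty);\mathscr{T})$ is zero. Therefore $\mathscr{T}$ is not constant on $(t_g,+\infty)$.

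By Lemma \ref{trace}, there is some $x\in\mathscr{X}_Z$ with $\A(x)<-t_g$. Since $\mathscr{C}$ contains no constant path, $x$ is a Reeb arc on $\Sigma$ with $T>0$. By (\ref{action}),
\[
T\leq\A(x)+\osc f<\osc f-t_-+2r\,\dist(g_0,g).
\]
The numbers $\osc f$, $t_-$ and $r$ depend neither on $Q$ nor on $\mathscr{C}$. Together with (\ref{dist}), this proves Theorem \ref{alt}.

\section{Proof of Theorem \ref{main}}

We use two known facts about a hypersurface of contact type in the cotangent bundle of a closed manifold. It carries a closed characteristic if the manifold is simply connected (Viterbo \cite{vit97}; this also follows from \cite{fp17}). It carries one also if it can be displaced from itself by a compactly supported Hamiltonian isotopy (Schlenk \cite{sch06}).

Let $\Sigma\subset T^*M$ satisfy (C3). It lifts diffeomorphically to the cotangent bundle of the covering of $M$ determined by the image of $\pi_1(\Sigma)$. The lift has the same characteristics, and it still satisfies (C3). So we may assume that $\pi_1(\Sigma)\to\pi_1(M)$ is surjective.

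Suppose first that $M$ is not compact. Then $\pi(\Sigma)$ lies in the interior of a compact connected domain $N\subset M$ with non-empty smooth boundary, and we can regard $\Sigma$ as a hypersurface in the cotangent bundle of the double of $N$. On the double there is a Morse function $\varphi$ with no critical point in $N$. The translation by a large multiple of $d\varphi$ displaces $\Sigma$, and this Hamiltonian isotopy can be cut off outside a compact set. So $\Sigma$ has a closed characteristic by \cite{sch06}.

If $M$ is compact and simply connected, \cite{vit97} applies.

Finally, let $M$ be compact and not simply connected. By (C3), the homomorphism $\pi_1(\Sigma)\to\R$ given by the periods of $\lambda|_\Sigma-\alpha$ factors through $\pi_1(M)$. Hence (\ref{beta}) holds for some closed one-form $\beta$ on $M$, and after a translation by $-\beta$ we may assume (C1). If $\Sigma$ has a contractible closed characteristic, there is nothing to prove. Otherwise we apply Theorem \ref{alt}, with $Q$ the diagonal and $\mathscr{C}$ any non-trivial free homotopy class. It gives a Reeb arc with $T>0$ and $x(T)=x(0)$, that is, a closed characteristic. This completes the proof of Theorem \ref{main}.

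\begin{rem}
\label{limits}
The homotopy classes are tied to each other by (\ref{lc}), which comes from the lower bound (\ref{action}) on the action of all the characteristic arcs. For a hypersurface of contact type which does not satisfy (C3) we have no such bound, and the present method says nothing about the existence of closed characteristics.
\end{rem}

\end{document}
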